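\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Hilbert schemes, Cherednik algebras and the Calogero-Moser system of a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Oo}{\mathcal O}
\newcommand{\fock}{\mathcal F}
\newcommand{\lehn}{\mathfrak L}
\newcommand{\Hilb}{\mathrm{Hilb}^n(X)}
\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
To a smooth projective surface $X$ we attach a quantum Calogero-Moser system of
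$n$ particles. Its Planck constant is the canonical class of $X$, and its coupling
constant is the class of the diagonal. The observables form a flat deformation of
$\Sym^n H^*(X)[x,y]$.

We prove that the Cartan subquotient of this algebra is the cohomology ring of the
Hilbert scheme of $n$ points on $X$. This extends the Hikita-Nakajima isomorphism
from the affine plane to every projective surface. The isomorphism is explicit in
both directions: Sutherland integrals go to Chern characters, and each Nakajima
basis vector goes to an operator given by a closed formula.

We also show that, for $n\ge3$ and $K_X\neq0$, no flat deformation of the
Lehn-Sorger algebra over $H^*(X^n)$ has this ring as its invariants. Costello and
Grojnowski had suspected that such deformations do not exist.
\end{abstract}

\section{Introduction}

The purpose of this paper is to obtain the cohomology ring of the Hilbert scheme of
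$n$ points on a surface from a system of exactly $n$ particles. The idea is to treat
the canonical class as Planck's constant. Passing from $K=0$ to $K\ne0$ then becomes
quantization.

We first recall the problem and what is known about it.

\medskip
Let $X$ be a smooth connected projective surface over $\C$. Put $H=H^*(X,\C)$, let
$K\in H^2$ be the canonical class, and let $\Delta\in H\otimes H$ be the class of
the diagonal. By \cite{groj,nak}, the sum of the spaces $H^*(\Hilb)$ is a Fock
space, freely generated by classes $q_m(h)$ with $m\ge1$ and $h\in H$. The work of
Lehn \cite{lehn} and of Li, Qin and Wang \cite{lqw} determines the cup product
recursively in these coordinates.

For $K=0$ there is a direct model. Lehn and Sorger \cite{ls} built an algebra $A_n$
out of $H^{\otimes n}$ and $S_n$, and proved that its $S_n$-invariants are
$H^*(\Hilb)$; see also \cite{fg}. Costello and Grojnowski \cite{cg} suggested that
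$A_n$ has no flat deformation which does the same for $K\neq0$. They instead
described the multiplication operators as integrals of motion of a
Calogero-Sutherland system with coefficients in $H$. That description uses a limit
in the number of particles, followed by a degeneration from invertible values of
$K$. More recently these operators have been placed in a $W$-algebra of the surface
\cite{mmsv}, and written out in terms of Nakajima operators \cite{lishi}.

For the affine plane a description of a different kind is available. Hikita
\cite{hikita} showed that $H^*(\mathrm{Hilb}^n(\C^2))$ is the ring of functions on
the fixed scheme of a torus acting on $\C^{2n}/S_n$. Nakajima conjectured an
equivariant version (see \cite{ktwwy}), which Krylov and Shlykov \cite{ks} proved:
the equivariant cohomology is the Cartan subquotient of the spherical rational
Cherednik algebra. These statements belong to the duality theory of conical
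symplectic resolutions. A general surface has neither a symplectic form nor a torus
action. We show that the dual algebra exists all the same.

\medskip
Let $\D_n$ be the algebra generated over $H^{\otimes n}$ by commuting positions
$x_i$, the inverses of the $x_i-x_j$, and commuting momenta $y_i$. We take the
commutation relations and the Hamiltonian to be
\begin{equation}\label{ham}
[y_i,x_j]=\delta_{ij}K_i,\qquad\qquad
\frac12\sum_i y_i^2+\sum_{i<j}\frac{\Delta_{ij}}{(x_i-x_j)^2}.
\end{equation}
Although $K$ is nilpotent, the equations of motion make sense and define a
derivation $\nabla$ of $\D_n$. Let $\A_n$ be the smallest $\nabla$-stable subalgebra
which contains the elements $\sum_i h_ix_i^a$, for $h\in H$ and $a\ge0$. Give $x_i$
weight $1$ and $y_i$ weight $-1$, and write $\A_n^k$ for the part of weight $k$. The
\emph{Cartan subquotient} of $\A_n$ is the algebra
\[
\B_n=\A_n^0\Big/\sum_{k>0}\A_n^{k}\A_n^{-k}.
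\]

\begin{theorem}\label{main}
i) For the filtration by order in the momenta, $\Gr\A_n=\Sym^nH[x,y]$.

ii) There is an isomorphism of graded rings $\varphi:\B_n\to H^*(\Hilb)$. It takes
the Sutherland integrals $I_k(h)$ of \eqref{Idef} to the tautological Chern
character classes $G_k(h)$ of \eqref{Gdef}.
\end{theorem}

The parameters in \eqref{ham} can be guessed from the case of two particles. If $K$
and $\Delta$ were numbers, the Hamiltonian would kill $(x_1-x_2)^{t/K}$ exactly when
$t^2-Kt+\Delta=0$. This is the quadratic relation in the cohomology of the blow-up
of $X\times X$ along the diagonal.

The inverse of $\varphi$ has a closed form in the Nakajima basis. For
$S\subseteq\{1,\dots,n\}$ put
\begin{equation}\label{Rdef}
R_S=\sum_{M}\ \prod_{\{i,j\}\in M}\frac{-\Delta_{ij}}{(x_i-x_j)^2}
\prod_{l\in S\text{ unmatched}}y_l ,
\end{equation}
where $M$ runs over the partial matchings of $S$. Define
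\begin{equation}\label{Thetadef}
\Theta\big(q_{m_1}(h^1)\cdots q_{m_\ell}(h^\ell)\big)=
m_1\cdots m_\ell\sum_{i_1,\dots,i_\ell\text{ distinct}}
(h^1x^{m_1-1})_{i_1}\cdots(h^\ell x^{m_\ell-1})_{i_\ell}\;
R_{\{1,\dots,n\}\setminus\{i_1,\dots,i_\ell\}}.
\end{equation}

\begin{theorem}\label{coords}
For every $f\in H^*(\Hilb)$, the operator $\Theta(f)$ lies in $\A_n^0$, and
$\varphi(\Theta(f))=f$. Hence
\[
\Theta(f\cup g)\equiv\Theta(f)\,\Theta(g)\quad\text{modulo }\sum_{k>0}\A_n^k\A_n^{-k}.
\]
\end{theorem}

The algebras $\A_n$ form a flat family as $K$ varies, but they are infinite
dimensional. Our last result concerns the finite dimensional family discussed in
\cite{cg}. We require the deformation to keep the structure of an algebra over
$H^*(X^n)$, which is part of the definition of $A_n$.

\begin{theorem}\label{nogo}
Suppose $K\ne0$ and $n\ge3$. Let $\tilde A$ be a graded $\C[[\epsilon]]$-algebra,
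free of finite rank, with an action of $S_n$ and a graded equivariant homomorphism
from $H^{\otimes n}$ to its centre. Suppose $\tilde A/\epsilon\tilde A\cong A_n$,
compatibly with these structures. Then there is no field $L\supset\C[[\epsilon]]$
for which $(\tilde A\otimes L)^{S_n}$ and $H^*(\Hilb)\otimes L$ are isomorphic as
graded algebras over $\Sym^nH$.
\end{theorem}

For $n=2$ such a family exists, by the quadratic relation above. We do not treat
deformations of $A_n$ which forget $H^*(X^n)$. Nor does Theorem \ref{coords} give a
rule free of cancellation, so it leaves open the positivity conjectures for the cup
product discussed in \cite{moz}.

\medskip
The proof of Theorems \ref{main} and \ref{coords} never inverts a cohomology class
on $X$. All our operators are given by universal formulas in $\Delta$ and $K$.
Identities between such formulas can be tested on semisimple Frobenius algebras,
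much as identities on Hilbert schemes are tested on toric surfaces in \cite{egl}.
Section 2 makes this precise, and section 3 defines the operators. Section 4 treats
the case $H=\C$, where Lehn's formula for the boundary operator turns out to be the
transformation law of $R$ under a change of coordinate. In section 5 we construct a
universal normal form for elements of $\A_n$. It is this that lets us carry a
quotient, and not only an identity, from semisimple algebras to $H^*(X)$. Section 6
recalls the geometry, and section 7 completes the proof. Theorem \ref{nogo} is
proved in section 8, which is independent of sections 2--7.

\subsection{Notation}

Vector spaces are $\mathbb Z/2$-graded. Commutativity, centres and brackets are
meant in the super sense, and Koszul signs are left implicit. We abbreviate
$x_i-x_j$ to $x_{ij}$, and put $\disc=\prod_{i<j}x_{ij}$.

If $E$ is a commutative algebra, $\Sym^nE$ denotes the invariants in
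$E^{\otimes n}$. For $f\in E$, we write $f_i$ for its copy in the $i$th factor, and
$P(f)=\sum_if_i$. M\"obius inversion on set partitions gives
\begin{equation}\label{newton}
\sum_{i_1,\dots,i_r\text{ distinct}}f^1_{i_1}\cdots f^r_{i_r}
=\sum_{\pi}c_\pi\prod_{b\in\pi}P(f^b),\qquad
c_\pi=\prod_{b\in\pi}(-1)^{|b|-1}(|b|-1)!.
\end{equation}
Here $\pi$ runs over the set partitions of $\{1,\dots,r\}$, and
$f^b=\prod_{j\in b}f^j$. The left side vanishes when $r>n$.

The boxes of a partition $\lambda$ are the pairs $(i,j)$ with $i\ge0$ and
$0\le j<\lambda_{i+1}$.

\section{Frobenius algebras and Fock space}

In this section we show how to test universal identities, and check that the Chern
character operators on Fock space are universal.

\subsection{Natural tensors}

A \emph{datum} is a finite dimensional commutative Frobenius algebra $(H,\int)$
together with an even element $K\in H$. We write $\Delta\in H\otimes H$ for the
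coproduct of $1$, and $e\in H$ for the image of $\Delta$ under multiplication. Thus
$(h_1-h_2)\Delta=0$ for all $h\in H$. A surface gives a datum, with $e=c_2(X)$.

A datum is \emph{split} if $H=\bigoplus_{s=1}^N\C1_s$ with orthogonal idempotents
$1_s$, and
\[
K=\sum_s(u_s+v_s)1_s,\qquad \Delta=\sum_su_sv_s\,1_s\otimes1_s,
\]
where $u_s>0>v_s$ and $u_s/v_s$ is irrational. We put $K_s=u_s+v_s$ and
$e_s=u_sv_s$; both are nonzero. We write elements of $H$ as $h=\sum h(s)1_s$.

A \emph{natural tensor} is a map $H^{\otimes p}\to H^{\otimes q}$ defined for all
data by one formula. The formula must be a linear combination of composites and
tensor products of the product, unit, coproduct, counit, permutations of factors,
and multiplication by $K$.

\begin{lemma}\label{test}
A natural tensor which vanishes for all split data vanishes for all data.
\end{lemma}
\begin{proof}
By the normal form for operations in a commutative Frobenius algebra \cite{kock},
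every composite is a tensor product of connected pieces. A connected piece
multiplies its inputs together, multiplies by some $K^ae^b$, and applies an iterated
coproduct or the counit. So a natural tensor is a sum of terms indexed by the set
partitions $\pi$ of its inputs and outputs. The term for $\pi$ is specified by a
polynomial $F_\pi$. Its variables are a pair $(K,e)$ for each block of $\pi$, and
finitely many of the scalars $\int K^ae^b$.

Suppose some $F_\pi$ is nonzero, and choose $\pi$ as fine as possible. In a split
datum, give the blocks of $\pi$ distinct colours $s=1,\dots,r$, and take the
corresponding matrix entry. Only $\pi$ contributes. Up to a monomial in the $e_s$,
the entry is $F_\pi$ evaluated at $(K_s,e_s)_{s\le r}$ and at
\[
\int K^ae^b=\sum_{s=1}^NK_s^ae_s^{b-1}.
\]
One of these sums is $\int e=N$. The others are sums of distinct nonconstant
monomials. No nontrivial combination of these monomials has zero differential, so
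for large $N$ these other sums and the $(K_s,e_s)_{s\le r}$ are algebraically
independent. The split data are Zariski dense, and $N$ is arbitrary. Hence the entry
is nonzero for some split datum.
\end{proof}

\subsection{Chern character operators}

For any datum, let $\fock=\bigoplus_n\fock^n$ be the free commutative algebra on
symbols $q_m(h)\in\fock^m$, $m\ge1$, which are linear in $h\in H$. Put
$1_n=q_1(1)^n/n!$. Symmetrization embeds $\fock^n$ in
$\bigoplus_{\mu\vdash n}H^{\otimes\ell(\mu)}$, so we may speak of natural maps to
and from $\fock^n$.

For $m\geq1$ define operators $L_m(h)$ and $\lehn$ on $\fock$ by
\begin{align}
L_m(h)1&=\tfrac12\sum_{0<r<m}q_rq_{m-r}(h_1\Delta),&
[L_m(h),q_r(h')]&=-r\,q_{m+r}(hh'),\label{vir}\\
\lehn1&=0,&
[\lehn,q_m(h)]&=mL_m(h)+\tbinom m2q_m(Kh).\label{lehn}
\end{align}
Here $q_rq_s(a\otimes b)$ means $q_r(a)q_s(b)$. We have
\begin{equation}\label{gen}
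[[\lehn,q_1(1)],q_m(h)]=-m\,q_{m+1}(h),
\end{equation}
so $\fock$ is generated from $1$ by $\lehn$ and the $q_1(h)$.

\begin{definition}\label{chern}
\emph{Chern character operators} for a datum are operators $G_k(h)$ on $\fock$, for
$k\ge0$ and $h\in H$, such that
\[
G_k(h)1=0,\qquad[G_k(h),\lehn]=0,\qquad[G_k(h),q_1(h')]=(\ad\lehn)^kq_1(hh').
\]
\end{definition}

\begin{lemma}\label{Gnat}
There are natural maps $H\otimes\fock^n\to\fock^n$ which equal
$h\otimes f\mapsto G_k(h)f$ for every datum that has Chern character operators.
\end{lemma}
\begin{proof}
Use \eqref{gen} to write a monomial of $\fock^n$ as a combination of words in
$\lehn$ and $q_1$, applied to $1$. Move $G_k(h)$ to the right by the rules of the
definition. Evaluate the resulting words by \eqref{vir} and \eqref{lehn}. Each step
is natural.
\end{proof}

Split data have Chern character operators. First let $H=\C$, $K=u+v$ and
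$\Delta=uv$. Identify $\fock$ with the ring of symmetric functions by
$q_m=-p_m/u$, and put $\alpha=-u/v$. Then $\lehn$ is $-v$ times the
Laplace-Beltrami operator
\[
\frac12\sum_{r,s}\Big((r+s)p_rp_s\frac{\partial}{\partial p_{r+s}}
+\alpha rs\,p_{r+s}\frac{\partial^2}{\partial p_r\partial p_s}\Big)
+(\alpha-1)\sum_m\binom m2p_m\frac{\partial}{\partial p_m}.
\]
So the Jack functions are an eigenbasis, with eigenvalues
$\sum_{(i,j)\in\lambda}(ju+iv)$. Multiplication by $p_1$ adds one box
\cite{stanley,mac}. Hence the diagonal operators with eigenvalues
\[
c_k(\lambda;u,v)=\sum_{(i,j)\in\lambda}(ju+iv)^k
\]
satisfy Definition \ref{chern}. For $\lambda\vdash n$, let $\varepsilon_\lambda$ be
the component of $1_n$ along the Jack function of $\lambda$.

For a general split datum, $\fock$ is a tensor product of $N$ such spaces. We have
$1_n=\sum\varepsilon_{\boldsymbol\lambda}$, summed over tuples
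$\boldsymbol\lambda=(\lambda^s)$ of total size $n$, where
$\varepsilon_{\boldsymbol\lambda}=\bigotimes\varepsilon_{\lambda^s}$. Moreover
\begin{equation}\label{Geig}
G_k(h)\,\varepsilon_{\boldsymbol\lambda}
=\Big(\sum_sh(s)\,c_k(\lambda^s;u_s,v_s)\Big)\varepsilon_{\boldsymbol\lambda}.
\end{equation}

\section{The Calogero-Moser system}

Fix a datum. Let
\[
\D_n=H^{\otimes n}\otimes\C[x_1,\dots,x_n,\disc^{-1}]\otimes\C[y_1,\dots,y_n].
\]
The product is defined by making $H^{\otimes n}$ central and setting
$[y_i,f]=K_i\,\partial f/\partial x_i$ for functions $f$. We filter $\D_n$ by
\emph{order} in the $y_i$; the associated graded ring is commutative. The
\emph{weight} was defined in the introduction. When $H=H^*(X)$ there is also a
cohomological \emph{degree}, with $\deg x_i=0$ and $\deg y_i=2$.

\begin{lemma}
There is an $H^{\otimes n}$-linear derivation $\nabla$ of $\D_n$ with
\[
\nabla x_i=y_i,\qquad\nabla y_i=2\sum_{j\ne i}\Delta_{ij}\,x_{ij}^{-3}.
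\]
\end{lemma}
\begin{proof}
The relations involving an $x_i$ are clearly preserved. For $i\ne j$, the element
$[\nabla y_i,y_j]+[y_i,\nabla y_j]$ is a multiple of $(K_i-K_j)\Delta_{ij}=0$.
\end{proof}

We define $\A_n$ and $\B_n$ as in the introduction. The derivation $\nabla$ has
weight $-2$ and raises order by at most one. It acts on symbols as
$\sum y_i\,\partial/\partial x_i$. Therefore
\begin{equation}\label{lift}
\frac{a!}{(a+b)!}\,\nabla^bP(hx^{a+b})\in\A_n
\end{equation}
has weight $a-b$, order at most $b$, and symbol $P(hx^ay^b)$.

The classical formulas for the integrals of the Calogero-Moser and Sutherland
systems, as sums over matchings (see \cite{op}), are polynomial in the coupling
constant. So they make sense in $\D_n$. The rational one is \eqref{Rdef}. The
trigonometric one is
\[
J_S(z)=\sum_M\ \prod_{\{i,j\}\in M}\frac{-\Delta_{ij}\,x_ix_j}{x_{ij}^2}
\prod_{l\in S\text{ unmatched}}(z-x_ly_l).
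\]
We omit $S$ when it is $\{1,\dots,n\}$, and indicate deleted indices by a
superscript. Define $I_k(h)\in\D_n$ by
\begin{equation}\label{Idef}
\sum_{k\ge0}I_k(h)z^{-k-1}=\Big(\sum_ih_iJ^{(i)}(z)\Big)J(z)^{-1}.
\end{equation}
Then $I_k(h)$ has weight $0$, order at most $k$, and symbol $P(hx^ky^k)$. The first
three are
\[
I_0(h)=\sum_ih_i,\qquad I_1(h)=\sum_ih_ix_iy_i,\qquad
I_2(h)=\sum_ih_i(x_iy_i)^2+2\sum_{i<j}h_i\Delta_{ij}\frac{x_ix_j}{x_{ij}^2}.
\]

For $i\in S$ we have $[R_S,x_i^m]=mK_ix_i^{m-1}R_{S\setminus i}$. So when $K$ is
invertible, formula \eqref{Thetadef} can be written
\begin{equation}\label{comm}
\Theta\big(q_{m_1}(h^1)\cdots q_{m_\ell}(h^\ell)\big)
=[\cdots[R,P(K^{-1}h^1x^{m_1})],\dots,P(K^{-1}h^\ell x^{m_\ell})].
\end{equation}
We use \eqref{Thetadef} on all of $\fock$. It sends $\fock^d$ to operators of weight
$d-n$.

\section{Cherednik algebras}

Throughout this section the datum is split with $H=\C$. We write $\hbar=u+v$ for
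$K$, so that $y_i=\hbar\,\partial/\partial x_i$ and $\Delta=uv$. We write $I_k$ for
$I_k(1)$. The facts in sections 4.1 and 4.2 are known; compare \cite{dg,ks}. We
derive them in the normalization we need.

\subsection{The spherical algebra}

The rational Cherednik algebra $\mathcal H$ is generated by the $x_i$, the group
$S_n$, and the Dunkl operators
\[
D_i=\hbar\frac{\partial}{\partial x_i}+u\sum_{j\ne i}\partial_{ij},\qquad
\partial_{ij}=x_{ij}^{-1}(1-s_{ij}).
\]
We use three standard facts \cite{eg,do,knop,mac}.

(a) The spherical subalgebra of $\mathcal H$ acts faithfully on symmetric functions,
by differential operators whose symbols lie in $\C[x,y]^{S_n}$.

(b) The elements $z_i=x_iD_i+u\sum_{j>i}s_{ij}$ commute. Symmetric polynomials in
them commute with $S_n$. They act on the Jack polynomial $P_\nu(x_1,\dots,x_n)$ of
parameter $\hbar/u$ by evaluation at $w_i=\hbar\nu_i+u(n-i)$.

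(c) The Sekiguchi operator
$\disc^{-1}\det\big(x_i^{n-j}(z-\hbar x_i\frac{\partial}{\partial x_i}-u(n-j))\big)$
acts on $P_\nu$ by $\prod_i(z-w_i)$. So it agrees with $\prod_i(z-z_i)$ on symmetric
functions.

Conjugate the operators in (a) by
$A\mapsto\disc^{u/\hbar}A\,\disc^{-u/\hbar}$. This does not change symbols. Call the
resulting algebra $U=U_n(u,v)\subset\D_n^{S_n}$, and identify it with the spherical
subalgebra.

\begin{proposition}\label{sph}
The algebra $U$ contains the Hamiltonian \eqref{ham}, the coefficients of $J(z)$,
and $R$. More precisely, these are $\frac12\sum D_i^2$, the coefficients of
$\prod(z-z_i)$, and $D_1\cdots D_n$. In particular $I_k=\sum z_i^k$.
\end{proposition}
\begin{proof}
The usual gauge transformation takes $\sum D_i^2$ to
$\sum y_i^2-2u(u-\hbar)\sum_{i<j}x_{ij}^{-2}$, and $u(u-\hbar)=-uv$.

To conjugate the Sekiguchi operator, take two further sets of variables and put
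\[
\Phi=-\frac u\hbar\log\disc(x')+\log\disc(x''),\qquad
\xi_i=\hbar x'_i\frac{\partial}{\partial x'_i}+ux''_i\frac{\partial}{\partial x''_i}.
\]
By the Leibniz rule, the conjugated operator is
\[
\sum_S(-1)^{|S|}\Big(e^{-\Phi}\prod_{i\in S}\xi_i\cdot e^{\Phi}\Big)\Big|_{x'=x''=x}\
\prod_{l\notin S}(z-x_ly_l).
\]
At $x'=x''=x$ we have $\xi_i\Phi=0$ and $\xi_i\xi_j\Phi=-uv\,x_ix_j/x_{ij}^2$.
Derivatives of $\Phi$ in three distinct indices vanish. So the sum is $J(z)$.

For $i<n$ we have $z_ix_n=x_n(z_i-us_{in})$, and $z_n=x_nD_n$. Use these to move
$x_n$ to the left in $z_1\cdots z_n$, and repeat with $x_{n-1}$, and so on. The
result is $z_1\cdots z_n=x_1\cdots x_nD_1\cdots D_n$. Since
$(-1)^nJ(0)=x_1\cdots x_nR$, this identifies $R$.
\end{proof}

\subsection{Ground states}

\begin{proposition}\label{ground}
For each $\lambda\vdash n$ there is a nonzero vector $\psi_\lambda$ in a $U$-module
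with the following properties. It is killed by the elements of negative weight, it
is an eigenvector for the elements of weight zero, and
$I_k\psi_\lambda=c_k(\lambda;u,v)\psi_\lambda$.
\end{proposition}
\begin{proof}
Let $V_\lambda$ be the Specht module. The algebra $U$ acts on the invariants in the
standard $\mathcal H$-module $\C[x]\otimes V_\lambda$. The invariants of degree $d$
are counted by semistandard tableaux of shape $\lambda$ whose entries lie in
$\{0,1,\dots\}$ and sum to $d$. So the lowest nonzero space of invariants is a line.
Let $\psi_\lambda$ span it. The first two properties follow.

Let $\mu$ be the weakly decreasing sequence in which $i$ occurs $\lambda_{i+1}$
times. Then $\psi_\lambda$ is the symmetrization of $x^\mu\otimes\eta$, where
$\eta\in V_\lambda$ is fixed by the stabilizer of $\mu$. This $\eta$ is the
seminormal vector of the tableau filled row by row with $n,n-1,\dots,1$. If $l$ lies
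in the box $(i,j)$, then $\mu_l=i$ and $\sum_{m>l}s_{lm}\eta=(j-i)\eta$.

On the standard module,
\[
z_l(x^\nu\otimes\zeta)=\hbar\nu_l\,x^\nu\otimes\zeta
+u\sum_{m\ne l}x_l\partial_{lm}(x^\nu)\otimes s_{lm}\zeta
+u\sum_{m>l}s_{lm}(x^\nu)\otimes s_{lm}\zeta .
\]
Work modulo monomials whose sorted exponent is strictly below that of $x^\nu$ in
dominance order. Then $x_l\partial_{lm}(x^\nu)$ is $x^\nu$, $0$ or $-s_{lm}(x^\nu)$,
according as $\nu_l$ is greater than, equal to, or less than $\nu_m$. Hence $z_l$
preserves the span of the terms whose sorted exponent is at most $\mu$. On this span
it acts on the coefficient of $x^\mu$ by $\hbar\mu_l+u\sum_{m>l}s_{lm}$. On $\eta$
this operator is $\hbar i+u(j-i)=ju+iv$.
\end{proof}

\subsection{Lehn's formula from $n$ particles}

\begin{proposition}\label{ward}
For $\lambda,\nu\vdash n$ we have
$\Theta(\varepsilon_\nu)\psi_\lambda=\delta_{\lambda\nu}\psi_\lambda$. In particular
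the $\varepsilon_\nu$ are nonzero, and form a basis of $\fock^n$.
\end{proposition}
\begin{proof}
Let $W=U/U^{>0}U$, where $U^{>0}$ is the part of positive weight. Then $U$ acts on
$W$ on the right, and $U^0$ acts on the left. Write $\rho(A)$ for right
multiplication by $A$, and put $\rho_m=\rho(P(x^m)/\hbar)$. By \eqref{comm},
$\Theta$ induces a map $\Theta:\fock\to W$ with
\[
\Theta(1)=R,\qquad\Theta q_m=\rho_m\Theta.
\]
We find operators on $W$ which correspond to $L_m$, $\lehn$ and $G_k$.

For each $k\geq0$ choose a polynomial $b_k$ with $b_k(w+\hbar)-b_k(w)=\hbar w^k$,
taking $b_1=w(w-\hbar)/2$. Put $\beta_k=\sum_ib_k(z_i)$. Define
\[
\mathcal G_k(A)=I_kA+\hbar^{-1}[\beta_k,A]\qquad(A\in W).
\]
These operators commute with each other, and
$[\mathcal G_k,\rho(A)]=\rho(\hbar^{-1}[\beta_k,A])$.

We compute in the faithful representation on the Jack polynomials $P_\nu$. There
$R=(x_1\cdots x_n)^{-1}z_1\cdots z_n$ lowers every $w_i$ by $\hbar$, so
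$\mathcal G_k(R)=0$. Multiplication by $P(x)$ is a sum of terms, the $i$th of which
raises $w_i$ by $\hbar$. The operation $\hbar^{-1}\ad\beta_k$ multiplies the $i$th
term by $w_i^k$. Thus
\begin{equation}\label{Gcal}
\mathcal G_k(R)=0,\qquad[\mathcal G_k,\mathcal G_1]=0,\qquad
[\mathcal G_k,\rho_1]=(\ad\mathcal G_1)^k\rho_1.
\end{equation}

Next we show that $\mathcal G_1\Theta=\Theta\lehn$. Put $E_m=\sum_ix_i^{m+1}y_i$.
The operator $\beta_1$ is $\frac12\sum x_i^2y_i^2$ plus a function, so
\[
[\beta_1,P(x^m)]=\hbar mE_m+\hbar^2\tbinom m2P(x^m).
\]
Hence $E_m\in U^{>0}$ for $m\geq1$, and
\[
[\mathcal G_1,\rho_m]=m\,\rho(E_m/\hbar)+\tbinom m2\hbar\,\rho_m,\qquad
[\rho(E_m/\hbar),\rho_r]=-r\rho_{m+r}.
\]
Comparing with \eqref{vir} and \eqref{lehn}, we see that it remains to prove
\begin{equation}\label{anomaly}
\rho(E_m/\hbar)R=\frac{uv}2\sum_{0<r<m}\rho_r\rho_{m-r}R\qquad\text{in }W.
\end{equation}

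Put $g(x)=x^{m+1}$. Each term of $R$ is a product of factors with disjoint indices,
and
\[
[y_l,E_m]=\hbar g'(x_l)y_l,\qquad
[x_{ij}^{-2},E_m]=2\hbar\,\frac{g(x_i)-g(x_j)}{x_{ij}}\,x_{ij}^{-2}.
\]
We also have the identity, familiar as the variation of the free boson propagator,
\[
\frac1{x_{ij}^2}\Big(g'(x_i)+g'(x_j)-2\,\frac{g(x_i)-g(x_j)}{x_{ij}}\Big)
=\sum_{0<r<m}r(m-r)\,x_i^{r-1}x_j^{m-r-1}.
\]
To check it, replace $g$ by $(1-tx)^{-1}$; the left side becomes
$t^3(1-tx_i)^{-2}(1-tx_j)^{-2}$. Combining these formulas gives
\begin{align*}
\hbar^{-1}[R,E_m]
&=(m+1)P(x^m)R+uv\sum_{i<j}\ \sum_{0<r<m}r(m-r)\,x_i^{r-1}x_j^{m-r-1}R^{(ij)}\\
&=(m+1)P(x^m)R+\frac{uv}{2}\sum_{0<r<m}\Theta(q_rq_{m-r}).
\end{align*}
Both $P(x^m)R$ and $E_mR$ vanish in $W$, so \eqref{anomaly} follows.

As $\fock$ is generated from $1$ by $\lehn$ and $q_1$, equation \eqref{Gcal} and
Definition \ref{chern} now give $\mathcal G_k\Theta=\Theta G_k$ for all $k$.

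Finally, an element of weight zero in $U^{>0}U$ kills $\psi_\lambda$. So each
$A\in W$ of weight zero has an eigenvalue $\chi_\lambda(A)$ on $\psi_\lambda$, and
$\chi_\lambda(\mathcal G_kA)=c_k(\lambda;u,v)\chi_\lambda(A)$. Since $u/v$ is
irrational, the $c_k$ separate partitions. Hence
$\chi_\lambda(\Theta(\varepsilon_\nu))=0$ for $\nu\ne\lambda$. On the other hand
$\sum_\nu\Theta(\varepsilon_\nu)=\Theta(1_n)=1$, by \eqref{Thetadef}.
\end{proof}

\section{Flatness}

We return to arbitrary data. The aim of this section is a normal form for elements
of $\A_n$ which is given by the same formula for every datum.

\subsection{Admissible operators}

For a split datum, $H^{\otimes n}$ is the algebra of functions on the colourings of
$\{1,\dots,n\}$ by $1,\dots,N$. So $\D_n^{S_n}$ is a product of algebras, indexed by
the numbers $(n_s)$ of particles of each colour. Put
\[
\U=\prod_{n_1+\dots+n_N=n}\ \bigotimes_sU_{n_s}(u_s,v_s)\ \subset\ \D_n^{S_n}.
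\]
Elements of $\U$ have polynomial symbols. Indeed, choose bases of the $U_{n_s}$ with
linearly independent symbols; their products again have linearly independent
symbols.

A \emph{natural operator} is a map $H^{\otimes p}\to\D_n$ defined for all data by
one finite sum $\sum_j\tau_j\otimes f_j$. Here the
$\tau_j:H^{\otimes p}\to H^{\otimes n}$ are natural tensors, and
$f_j\in\C[x,\disc^{-1}]\otimes\C[y]$. It is \emph{admissible} if its values lie in
$\U$ for every split datum.

\begin{lemma}\label{adm}
Admissible operators are closed under sums, products, $\nabla$, and precomposition
with natural tensors. The operators $P(hx^a)$, $I_k(h)$ and $\Theta|_{\fock^n}$ are
admissible.
\end{lemma}
\begin{proof}
Naturality is clear from the formulas. In a split datum, $\Delta_{ij}$ vanishes
unless $i$ and $j$ have the same colour. So on each factor of $\U$, the derivation
$\nabla$ is the sum over $s$ of $K_s^{-1}$ times the commutator with the Hamiltonian
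of colour $s$. Likewise $J(z)$ and $R$ are products over the colours. The operators
$P(hx^a)$ and $I_k(h)$ are the sums over $s$ of $h(s)$ times the corresponding
operator of colour $s$. Now apply Proposition \ref{sph} and \eqref{comm}.
\end{proof}

\subsection{The normal form}

A \emph{system of lifts} is a choice, for all $a,b\ge0$, of an admissible operator
$h\mapsto T(hx^ay^b)$ of weight $a-b$, order at most $b$, and symbol $P(hx^ay^b)$.
For example \eqref{lift} is one.

Given a system of lifts, define $Q:H[x,y]^{\otimes n}\to\D_n$ on tensor products of
monomials $f^j=h^jx^{a_j}y^{b_j}$ by
\[
Q(f^1\otimes\dots\otimes f^n)=\frac1{n!}\sum_\pi c_\pi\prod_{b\in\pi}T(f^b).
\]
The factors are written from left to right in order of decreasing weight. Ties are
broken by the least elements of the blocks. The map $Q$ preserves weight. If
$F\in\Sym^nH[x,y]$ is homogeneous of degree $d$ in $y$, then by \eqref{newton} the
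operator $Q(F)$ has order at most $d$ and symbol $F$.

\begin{lemma}\label{normal}
Every admissible operator $A$ can be written as $A=Q\circ F$, where
$F:H^{\otimes p}\to\Sym^nH[x,y]$ has natural tensors as its coefficients. This
identity holds for all data.
\end{lemma}
\begin{proof}
We induct on a bound $d$ for the order of $A$. Let $F_d$ be the symbol of $A$ in
order $d$. Expand it in a basis of $\C[x,\disc^{-1},y]$ which extends a basis of
$\C[x,y]$. The coefficients are natural tensors. For split data $F_d$ is polynomial
and $S_n$-invariant. By Lemma \ref{test}, it has these two properties for all data.
So $A-Q\circ F_d$ is admissible and has order less than $d$.
\end{proof}

\begin{theorem}\label{flat}
For every datum, $\A_n$ is the span of the values of the admissible operators. For
every system of lifts, $Q:\Sym^nH[x,y]\to\A_n$ is bijective. Moreover
$\Gr\A_n=\Sym^nH[x,y]$.
\end{theorem}
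\begin{proof}
Let $\A'$ be the span in question. It contains $\A_n$ by Lemma \ref{adm}. By Lemma
\ref{normal} it equals $Q(\Sym^nH[x,y])$, whichever lifts are used. With the lifts
\eqref{lift}, the image of $Q$ lies in $\A_n$. So $\A'=\A_n$. The remaining
statements hold because the symbol of $Q(F)$ is the part of $F$ of highest degree
in $y$.
\end{proof}

This proves Theorem \ref{main}(i), and shows that $I_k(h)$ and $\Theta(\fock^n)$ lie
in $\A_n^0$. If we use $Q$ to transport the product to $\Sym^nH[x,y]$, then Lemma
\ref{normal} shows that the structure constants are polynomial in $K$. So the $\A_n$
form a flat family.

\subsection{The size of the Cartan subquotient}

The next argument is a version with coefficients in $H$ of the spanning argument in
\cite{hikita}. Put
\[
C_n=\Sym^nH[x,y]\big/\big(P(hx^ay^b):h\in H,\ a\ne b\big).
\]

\begin{proposition}\label{bound}
$\Gr\B_n$ is a quotient of $C_n$, and $\dim C_n\le\dim\fock^n$.
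\end{proposition}
\begin{proof}
By \eqref{newton}, the $P(hx^ay^b)$ generate $\Sym^nH[x,y]$. So $C_n$ is the Cartan
subquotient of this commutative algebra. The first claim then follows from Theorem
\ref{flat}.

Fix a homogeneous basis of $H$ which contains $1$. Since $P(1)=n$, the algebra $C_n$
is spanned by the monomials
\[
M=\prod_{j=1}^rP\big(h^j(xy)^{k_j}\big),
\]
where the $h^j$ belong to the basis and $(h^j,k_j)\ne(1,0)$. Put $d=\sum k_j$, and
call $r+d$ the size of $M$.

Suppose $r+d>n$. Apply \eqref{newton} to $h^1x^{k_1},\dots,h^rx^{k_r}$ and $d$
copies of $y$. The left side is zero. In $C_n$, a set partition contributes only if
all its blocks have weight zero. In particular each block must contain some
$h^jx^{k_j}$. The partitions with exactly one of these in each block contribute
$(-1)^dd!\,M$ in total. The others contribute monomials of smaller size.

So $C_n$ is spanned by the monomials of size at most $n$. These correspond
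bijectively to the basis vectors $\prod_jq_{k_j+1}(h^j)\cdot q_1(1)^{n-r-d}$ of
$\fock^n$.
\end{proof}

\section{Hilbert schemes}

Let $(H,K)$ be the datum of the surface $X$. We state the two geometric results that
we use. Let $\Xi\subset\Hilb\times X$ be the universal subscheme, and let $p$ and
$p_X$ be the projections from $\Hilb\times X$. Put $\Oo^{[n]}=p_*\Oo_\Xi$. For
homogeneous $h\in H$, define classes $G_k(h)$ of degree $\deg h+2k$ by
\begin{equation}\label{Gdef}
\sum_{k\ge0}\frac{G_k(h)}{k!}=p_*\big(\mathrm{ch}(\Oo_\Xi)\cdot p_X^*(\mathrm{td}(X)\,h)\big).
\end{equation}

\begin{theorem}[Grojnowski \cite{groj}, Nakajima \cite{nak}]
The Nakajima creation operators $q_m(h)$ identify $\fock^n$ with $H^*(\Hilb)$. The
unit class is $1_n$.
\end{theorem}

\begin{theorem}[Lehn \cite{lehn}, Li-Qin-Wang \cite{lqw}]\label{geom}
Cup product with $c_1(\Oo^{[n]})$ is the operator $\lehn$ of \eqref{lehn}. The
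operators of cup product with the classes $G_k(h)$ are Chern character operators in
the sense of Definition \ref{chern}.
\end{theorem}

The first statement is Theorem 3.10 of \cite{lehn}, whose sign conventions we
follow. The second is Theorem 4.2 of \cite{lehn}, extended to arbitrary cohomology
classes in \cite{lqw}; it is recalled in this form in section 3 of \cite{ls}.

\section{Cherednik algebras and Hilbert schemes}

We now prove Theorem \ref{main}(ii) and Theorem \ref{coords}. From here on we use
the system of lifts with $T(hx^ky^k)=I_k(h)$, and with \eqref{lift} when $a\neq b$.

Consider a datum which has Chern character operators. Let $F\in\Sym^nH[x,y]$ have
weight zero. Each product in the definition of $Q(F)$ either ends with a factor of
negative weight, or consists entirely of factors $I_k(h)$. Discard the products of
the first kind. In those of the second kind, replace each $I_k(h)$ by $G_k(h)$.
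Apply the resulting operator to $1_n$, and call the answer $\varphi(Q(F))$. Since
$Q$ is bijective, this defines a linear map
\[
\varphi:\A_n^0\to\fock^n.
\]

\begin{proposition}\label{three}
The map $\varphi$ has the following properties.

i) $\varphi(AA')=0$ for $A\in\A_n^k$ and $A'\in\A_n^{-k}$ with $k>0$.

ii) $\varphi(I_k(h)A)=G_k(h)\varphi(A)$ for $A\in\A_n^0$.

iii) $\varphi(\Theta(f))=f$ for $f\in\fock^n$.
\end{proposition}
\begin{proof}
By Theorem \ref{flat}, we may take $A$ and $A'$ to be values of admissible operators
of the given weights. By Lemmas \ref{normal} and \ref{Gnat}, the composite of
$\varphi$ with an admissible operator of weight zero is given by a natural tensor.
So both sides of each identity are given by natural tensors. By Lemma \ref{test}, we
may assume that the datum is split.

For a tuple $\boldsymbol\lambda$ of total size $n$, put
$\psi_{\boldsymbol\lambda}=\bigotimes_s\psi_{\lambda^s}$. The algebra $\U$ acts on
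the corresponding module through the factor with $n_s=|\lambda^s|$. By Proposition
\ref{ground}, a pure tensor with a factor of negative weight kills
$\psi_{\boldsymbol\lambda}$. So every element of $\U$ of negative weight kills
$\psi_{\boldsymbol\lambda}$, and every element $A$ of weight zero acts on it by a
scalar $\chi_{\boldsymbol\lambda}(A)$. The scalar
$\chi_{\boldsymbol\lambda}(I_k(h))$ is the eigenvalue in \eqref{Geig}. The
definition of $\varphi$ therefore gives
\[
\varphi(A)=\sum_{\boldsymbol\lambda}\chi_{\boldsymbol\lambda}(A)\,\varepsilon_{\boldsymbol\lambda}.
\]
This proves (i) and (ii).

For (iii), note that the component of $\Theta(\varepsilon_{\boldsymbol\nu})$ in the
factor $(n_s)$ is the tensor product of the $n_s$-particle operators
$\Theta(\varepsilon_{\nu^s})$. These have weights $|\nu^s|-n_s$, which sum to zero.
If the weights are not all zero, one is negative, and the product kills
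$\psi_{\boldsymbol\lambda}$. If they are all zero, Proposition \ref{ward} applies.
Hence
$\chi_{\boldsymbol\lambda}(\Theta(\varepsilon_{\boldsymbol\nu}))
=\delta_{\boldsymbol\lambda\boldsymbol\nu}$. So $\varphi\Theta$ fixes the basis
$\varepsilon_{\boldsymbol\nu}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main}(ii) and \ref{coords}]
By Theorem \ref{geom}, Proposition \ref{three} applies to the datum of $X$. By (i),
$\varphi$ descends to $\B_n$. The description of $Q(F)$ above shows that $\B_n$ is
spanned by products of the $I_k(h)$. We have $\varphi(1)=\varphi(\Theta(1_n))=1_n$.
So by (ii), $\varphi$ takes each such product to the cup product of the
corresponding classes $G_k(h)$. Thus $\varphi$ is a homomorphism of graded rings. It
is surjective by (iii), and hence injective by Proposition \ref{bound}. By (iii)
again, its inverse is induced by $\Theta$.
\end{proof}

Since $J'(z)J(z)^{-1}=\sum I_k(1)z^{-k-1}$ and
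$G_k(1)=k!\,\mathrm{ch}_k(\Oo^{[n]})$, the isomorphism takes $J(z)$ to the Chern
polynomial $\sum_r(-1)^rc_r(\Oo^{[n]})z^{n-r}$. We also obtain two statements in the
form of Hikita's original theorem.

\begin{corollary}
i) If $K=0$, then $\A_n$ is commutative, and $H^*(\Hilb)$ is the ring of functions
on the fixed scheme of the action of $\C^\times$ on $\operatorname{Spec}\A_n$.

ii) For any $X$, filter $H^*(\Hilb)$ by giving the generator $G_k(h)$ order $k$. The
associated graded ring is $C_n$, the ring of functions on the fixed scheme of
$\C^\times$ in $\operatorname{Spec}\Sym^nH[x,y]$.
\end{corollary}
\begin{proof}
For a commutative algebra, the Cartan subquotient is the quotient by the ideal
generated by the elements of nonzero weight. This gives (i). For (ii), the
surjection $C_n\to\Gr\B_n$ is bijective, because
$\dim C_n\le\dim\fock^n=\dim\B_n$.
\end{proof}

\section{Deformations of the Lehn-Sorger algebra}

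In this section we prove Theorem \ref{nogo}. The point is that any deformation keeps
the braid relations among transpositions. These force the square of a transposition
to commute with its neighbours, which leaves no room for the canonical class.

\subsection{The algebra $A_n$}

For $\sigma\in S_n$, let $O_\sigma$ be the cohomology of the fixed locus of $\sigma$
in $X^n$. It is a quotient of $H^{\otimes n}$, with one factor $H$ for each cycle.
Let $|\sigma|$ be $n$ minus the number of cycles. We need the following facts from
\cite{ls}. As a module over the central subalgebra $H^{\otimes n}$,
\[
A_n=\bigoplus_\sigma O_\sigma\cdot\sigma,\qquad\deg\sigma=2|\sigma|.
\]
The group $S_n$ acts by conjugating permutations and permuting the factors. The
product in $A_n$ of a shortest factorization of $\sigma$ into transpositions is
$\sigma$.

Let $\mathfrak i\subset H\otimes H$ be the kernel of multiplication. By Poincar\'e
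duality its annihilator is $(H\otimes H)\Delta$. We write $\mathfrak i_{ij}$ for its
copy in the factors $i$ and $j$.

Every derivation $\partial$ of $H$ of degree at most $-2$ is zero. Indeed, for
$a\in H^2$ we have $0=\partial(a^3)=3a^2\partial(a)$, and $a^2\ne0$ for general $a$.
So $\partial$ kills $H^2$. It also kills $H^1$, and these two spaces generate $H$ by
the hard Lefschetz theorem.

\subsection{Lifting the transpositions}

Let $\tilde A$ be as in Theorem \ref{nogo}.

\begin{lemma}
The transpositions have lifts $t_{ij}=t_{ji}\in\tilde A$ of degree $2$ which are
permuted by $S_n$ and satisfy $\mathfrak i_{ij}t_{ij}=0$.
\end{lemma}
\begin{proof}
Let $Z$ be the centralizer of $(12)$. Suppose that $t$ is a $Z$-invariant lift of
$(12)$ with $\mathfrak i_{12}t\subset\epsilon^m\tilde A$. Such a lift exists for
$m=1$. Then $r\mapsto\epsilon^{-m}rt \bmod\epsilon$ is a map $\mathfrak i\to A_n$ of
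$H\otimes H$-modules. We examine its component in each $O_\sigma\cdot\sigma$.

If $1$ and $2$ lie in different cycles of $\sigma$, then $O_\sigma$ is free over the
Frobenius algebra $H\otimes H$, and so is injective. Hence this component extends to
$H\otimes H$.

If they lie in the same cycle, the component factors through
$\mathfrak i/\mathfrak i^2$. So it corresponds to a derivation $H\to O_\sigma$ of
degree $2-2|\sigma|$. The $H$-module $O_\sigma$ is free, with generators in
nonnegative degrees. Hence this derivation vanishes when $|\sigma|\ge2$. It also
vanishes when $\sigma=(12)$. Indeed $(12)$ acts trivially on that summand, while it
changes the sign of $(h_1-h_2)t$.

So the map is $r\mapsto ra$ for some $a\in A_n$ of degree $2$. Lift $a$ to
$\tilde A$, and average $t-\epsilon^ma$ over $Z$. This improves $m$ to $m+1$. In the
limit we obtain $t_{12}$, and we define the other $t_{ij}$ by equivariance.
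\end{proof}

To a product of elements $t_{ij}$ associate the graph on $\{1,\dots,n\}$ with these
edges. If the graph has $c$ components, then $H^{\otimes n}$ acts on the product
through $H^{\otimes c}$. Hence
\begin{equation}\label{kill}
\text{classes in $H^{\otimes n}$ of degree greater than $4c$ kill the product.}
\end{equation}
Choose a shortest factorization of each $\sigma$, and lift it. This gives a map
$\bigoplus O_\sigma[[\epsilon]]\to\tilde A$ of $H^{\otimes n}[[\epsilon]]$-modules.
It is an isomorphism modulo $\epsilon$, and so is an isomorphism. Consequently the
elements of degree $4$ killed by $\mathfrak i_{12}$ are spanned by $\Delta_{12}$ and
by the degree $4$ parts of the summands in which $1$ and $2$ share a cycle.

\begin{lemma}\label{braid}
For distinct $i,j,k$ we have $t_{ij}t_{jk}=t_{jk}t_{ki}=t_{ki}t_{ij}$.
\end{lemma}
\begin{proof}
The elements of degree $4$ killed by both $\mathfrak i_{12}$ and $\mathfrak i_{23}$
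form a direct summand of rank two over $\C[[\epsilon]]$. It is stable under $S_3$,
and its reduction is spanned by the two $3$-cycles. The cyclic permutation of
$1,2,3$ has finite order, and acts trivially on the reduction. So it acts trivially
on the summand, which contains $t_{12}t_{23}$.
\end{proof}

Since $t_{12}^2$ is killed by $\mathfrak i_{12}$, we can write
\begin{equation}\label{square}
t_{12}^2=c\,\Delta_{12}+\gamma\,t_{12}
+\sum_{k>2}b_k(t_{12}t_{1k}+t_{1k}t_{12})+\sum_{2<k<l}b_{kl}\,t_{12}t_{kl}.
\end{equation}
Here $c,b_k,b_{kl}\in\C[[\epsilon]]$, and $\gamma\in O_{(12)}[[\epsilon]]$ has
degree $2$. The products $t_{12}t_{1k}$ and $t_{1k}t_{12}$ have the same coefficient
because $(12)$ fixes $t_{12}^2$ and, by Lemma \ref{braid}, exchanges them.

\begin{lemma}\label{gamma}
The class $\gamma$ restricts to zero in $O_{(123)}[[\epsilon]]$.
\end{lemma}
\begin{proof}
By Lemma \ref{braid},
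\[
t_{12}^2t_{23}=t_{12}t_{13}t_{12}=t_{23}t_{12}^2,\qquad
t_{23}t_{12}=t_{13}t_{23},\qquad t_{23}t_{13}=t_{12}t_{23}.
\]
So $t_{23}$ commutes with $t_{12}^2$ and with $t_{12}t_{13}+t_{13}t_{12}$. Take the
commutator of \eqref{square} with $t_{23}$, and multiply by a class
$r\in H^{\otimes n}$ of degree $4n-10$. The terms involving an index greater than
$3$ vanish by \eqref{kill}. What remains is
\[
r\gamma\,(t_{12}t_{23}-t_{23}t_{12})=0.
\]
The two products generate different summands $O_{(123)}[[\epsilon]]$. The ring
$O_{(123)}$ satisfies Poincar\'e duality in degree $4n-8$, and $r$ is arbitrary. So
$\gamma$ vanishes there.
\end{proof}

\subsection{The cube of the boundary}

\begin{proof}[Proof of Theorem \ref{nogo}]
Write $S=\Sym^nH=H^*(X^n/S_n)$, $\delta=c_1(\Oo^{[n]})$ and $t=\sum_{i<j}t_{ij}$.
Let $s\in S$ have degree $4n-6$. We compute $t^3s$ and $\delta^3s$.

By \eqref{kill}, $t^3s=\sum t_{ij}^3s$. Substituting \eqref{square} twice and using
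\eqref{kill} again gives $t_{12}^3s=c\gamma\Delta_{12}s$. Thus
\[
t^3s=c\,\Gamma s,\qquad\Gamma=\sum_{i<j}\gamma^{ij}\Delta_{ij},
\]
where the $\gamma^{ij}$ are the translates of $\gamma$.

The pushforward of $\delta^3$ to $X^n/S_n$ is a homology class of dimension $4n-6$.
It can be computed on the open set of cycles with at most one double point, whose
complement has real dimension $4n-8$. Over this set, $\Hilb$ is the quotient by $S_n$
of the blow-up of $X^n$ along its diagonals. The class $\delta$ pulls back to minus
the sum of the exceptional divisors. The cube of the exceptional divisor over the
$ij$th diagonal pushes forward to $K_i\Delta_{ij}$. Hence
\[
\delta^3s=-\Big(\sum_{i<j}K_i\Delta_{ij}\Big)s.
\]

Suppose that an isomorphism as in the theorem exists. The invariants of degree $2$
in $\tilde A\otimes L$ are $(S^2\otimes L)\oplus Lt$. Both $t$ and $\delta$ are
killed by $S^{4n-2}$, whereas $S^2$ pairs perfectly with $S^{4n-2}$. So $\delta$ maps
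to $at$ for some $a\in L$. Poincar\'e duality in $S$ now gives
\[
a^3c\sum_{i<j}\gamma^{ij}\Delta_{ij}=-\sum_{i<j}K_i\Delta_{ij}.
\]

Pull this back along the map $X\times X\to X^n$, $(p,p')\mapsto(p,p',\dots,p')$, and
take the K\"unneth component in $H^4\otimes H^2$. The terms with $i>1$ lie in
$H\otimes H^4$, so they contribute nothing. On the left, the terms with $i=1$ vanish
by Lemma \ref{gamma}. On the right they contribute
$-(n-1)\,[\mathrm{pt}]\otimes K$. So $K=0$, contrary to our assumption.
\end{proof}

\end{document}
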